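\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\I{{\mathcal I}}
\def\N{{\mathcal N}}
\def\E{{\mathcal E}}
\def\A{{\mathcal A}}
\def\SL{{\mathbf{SL_n}}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{$H^k(\SL(\ZZ[t]);\QQ)$ is infinite dimensional\\ exactly when $k\geq n-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For $n\geq 3$, we show that $H^k(\SL(\ZZ[t]);\QQ)$ is infinite dimensional when $k\geq n-1$ and equals $H^k(\SL(\ZZ);\QQ)$ when $k\leq n-2$, and that $\SL(\ZZ[t])$ is of type $F_{n-2}$. The proofs combine the Euclidean building for $\SL(\QQ((t^{-1})))$ with Volodin's space from algebraic $K$-theory.
\end{abstract}

\section{Introduction}

Suslin proved that finitely many elementary matrices generate $\SL(\ZZ[t])$ when $n\geq3$ \cite{Su77}. Krsti\'c-McCool showed that there is no finite presentation when $n=3$ \cite{KM}, and Bux-Mohammadi-Wortman showed that property $FP_{n-1}$ fails for every $n$ \cite{BMW}. For $n\geq5$ the group is finitely presented, by work of Rehmann-Soul\'e \cite{RS} and stability for $K_2$.

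The failure of a finiteness property does not by itself produce cohomology. In \cite{Kn}, Knudson shows that $H_k(\mathbf{SL_2}(\ZZ[t]);\ZZ)$ is infinitely generated for all $k\geq1$. In \cite{We}, Wendt shows that homotopy invariance fails for the second integral homology of rank two groups. In \cite{CK}, Cesa-Kelly state that $H^2(\mathbf{SL_3}(\ZZ[t]);\QQ)$ is infinite dimensional. In \cite{Go}, Goroff points out that their cocycles are not shown to be nonzero, and proves the statement for a subgroup of finite index.

Our main result includes the statement of Cesa-Kelly, with an independent proof, and covers every rank and every degree:

\begin{theorem}\label{main}
Let $n\geq3$.
\begin{enumerate}
\item If $k\geq n-1$, then $H^k(\SL(\ZZ[t]);\QQ)$ is infinite dimensional.
\item If $k\leq n-2$, then $H^k(\SL(\ZZ[t]);\QQ)\to H^k(\SL(\ZZ);\QQ)$ is an isomorphism.
\end{enumerate}
\end{theorem}

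We also show that the theorem of Bux-Mohammadi-Wortman is sharp:

\begin{theorem}\label{fin}
If $n\geq3$, then $\SL(\ZZ[t])$ is of type $F_{n-2}$.
\end{theorem}

Throughout, $n\geq3$, $R=\ZZ[t]$, $\Gamma=\SL(R)$, and $\Gamma^\QQ=\SL(\QQ[t])$.

First, we will prove a version over $\ZZ$ of Schulz's theorem on hemisphere complexes \cite{Sch}. Next, we will show that the homology of the Volodin space of $\Gamma$ is stable through degree $n-3$. This is one degree more than Suslin's general theorem gives \cite{Su82}. Then we will push chains of dimension at most $n-2$ into a bounded part of that space, using hemispheres as descending links in the manner of Bux-K\"ohl-Witzel \cite{BKW}. These steps lead to Theorem~\ref{fin} and to part 2 of Theorem~\ref{main}. Finally, we will prove part 1 by pairing cycles with a cocycle defined on the building. That strategy is the one of Wortman \cite{Wo} and of \cite{CK,Go}, but our cycles and cocycle are different.

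\section{Preliminaries}

Write $[n]=\{1,\dots,n\}$, let $e_1,\dots,e_n$ be the standard basis, and let $e_{ij}(a)$ be an elementary matrix. For $S\subseteq[n]$, let $1_S$ be the indicator vector and $\ZZ^S\leq\ZZ^n$ the coordinate summand. A \emph{weight} is a vector $\lambda\in\RR^n$ with coordinate sum $0$. We regard it as a linear form and put $\lambda(S)=\lambda(1_S)$. A space is \emph{$d$-acyclic} if its reduced integral homology vanishes in degrees at most $d$. Finitely generated projective $R$-modules are free \cite{Se}, so any surjection $R^m\to R$ is a coordinate function for some basis.

We denote by $X$ the Euclidean building for $\SL(\QQ((t^{-1})))$. Its standard apartment is $\A=\RR^n/\RR1_{[n]}$. The vertices of $\A$ are the classes of integer vectors, and the simplices containing a vertex $x$ are
$$x*\eta=\{x\}\cup\{x+1_S\mid S\in\eta\},$$
where $\eta$ is a possibly empty chain of nonempty proper subsets of $[n]$. By \cite{So}, the sector $\mathcal S=\{x_1\geq\dots\geq x_n\}$ is a strict fundamental domain for $\Gamma^\QQ$.

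\subsection{Cell Stabilizers}\label{stab}

Subscripts denote stabilizers. An element $g\in\Gamma^\QQ$ fixes a point $x\in\A$ exactly when $\deg g_{ij}\leq x_i-x_j$ for all $i,j$.

Let $Q$ be an ordered partition of $[n]$ into $|Q|$ blocks. Let $U_Q(R)$ be the group of matrices which agree with the identity except in positions $(i,j)$ where the block of $i$ precedes the block of $j$. Put $U_Q=U_Q(\ZZ)$, and let $U$ be the upper unitriangular subgroup of $\SL(\ZZ)$. We call $Q$ \emph{adapted} to a vector if the vector is constant on each block and weakly decreases from each block to the next.

Suppose $Q$ is adapted to a vertex $x$. Taking the coefficient of $t^{x_i-x_j}$ in each entry $g_{ij}$ defines a surjection $U_Q(R)\cap\Gamma_x\to U_Q$. An element fixes $x+1_S$ exactly when its image preserves $\ZZ^S$.

\subsection{Descending links}

Let $\Sigma$ be the poset of nonempty proper subsets of $[n]$. Through $S\mapsto\ZZ^S$, its order complex lies in the complex of flags of summands of $\ZZ^n$. For $\I\subseteq\Sigma$, let $U_Q\I$ be the union of the $U_Q$-translates of the full subcomplex on $\I$. That subcomplex is a strict fundamental domain, so each vertex of $U_Q\I$ has a \emph{type} in $\I$.

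Put $\hat\I=\I\cup\{\emptyset,[n]\}$. For a weight $\lambda$, put $\N=\{S\mid\lambda(S)<0\}$. We call $\I$ \emph{$\lambda$-admissible} if
\begin{enumerate}
\item $\N\subseteq\I\subseteq\{S\mid\lambda(S)\leq0\}$, and
\item whenever $A\subseteq S\subseteq B$ with $A,B\in\hat\I$ and $\lambda_i=0$ for all $i\in B-A$, we have $S\in\hat\I$.
\end{enumerate}

\begin{proposition}\label{hemi}
If $\I$ is $\lambda$-admissible and $Q$ is adapted to $\lambda$, then $U_Q\I$ is $(|Q|-3)$-acyclic.
\end{proposition}

Two lemmas come first. Call $\E\subseteq\Sigma$ \emph{flat} if $\E=\{S\in\Sigma\mid 1_S\in W\}$ for a linear subspace $W$ with $1_{[n]}\in W\subseteq\ker\lambda$.

\begin{lemma}\label{cone}
Let $Q$ be any ordered partition, $\E$ a flat family, and $\mu$ a weight. Then $U_Q(\N\cup\E)$ retracts onto $U_Q(\N\cup\{S\in\E\mid\mu(S)\leq0\})$.
\end{lemma}

\begin{proof}
Let $\mu'$ be a weight close to $\mu$ and injective on $\Sigma$. We delete the types $S\in\E$ with $\mu(S)>0$ in decreasing order of $\mu'$. Just before $S$ is deleted, the remaining types are $\I=\N\cup\{T\in\E\mid\mu'(T)\leq\mu'(S)\}$. No two vertices of type $S$ are adjacent, so it is enough to contract the link of $\ZZ^S$ inside $U_Q(\I-\{S\})$.

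Suppose $A\subseteq S\subseteq B$ with $A,B\in\hat\I$, and let $T=A\cup(B-S)$. Then $1_T=1_A+1_B-1_S$. If $A$ or $B$ is in $\N$, then so is $T$. Otherwise $1_T\in W$ and $\mu'(T)\leq\mu'(S)$. In both cases $T\in\hat\I$.

A point of $\Sigma$ is a nonconstant function $p:[n]\to\RR$, up to constants and positive scaling, and it lies in the simplex spanned by its superlevel sets. For $p$ in the link of $S$ in $\I$, consider the path $p-r1_S$, $0\leq r\leq\infty$. It ends at $[n]-S$. Every superlevel set along it is a set $T$ as above, different from $S$.

Let $L\leq U_Q$ be the stabilizer of both $\ZZ^S$ and $\ZZ^{[n]-S}$. The link of $\ZZ^S$ in $U_Q\I$ is the $L$-orbit of its link in $\I$, and an element of $L$ which fixes $p$ fixes the whole path. So the paths extend $L$-equivariantly to the required contraction.
\end{proof}

\begin{lemma}\label{retract}
If $\lambda\neq0$ and $\lambda_1\geq\dots\geq\lambda_n$, then $U\N$ is a retract of $U\Sigma$.
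\end{lemma}

\begin{proof}
Lemma~\ref{cone}, with $(0,\lambda)$ in place of $(\lambda,\mu)$, retracts $U\Sigma$ onto $U(\N\cup\E)$ for the flat family $\E=\{S\mid\lambda(S)=0\}$.

Now let $\E$ be any flat family and $s$ the transposition $(i,i+1)$. The family $\E'=\{sS\mid S\in\E,\ \lambda(sS)=0\}$ is flat. We will construct a map
$$U(\N\cup\E)\to U(\N\cup\E')$$
which is the identity on $U\N$. This suffices. Indeed, for any $S\in\Sigma$ some permutation $w$ has $\lambda(wS)\neq0$, so a suitable sequence of such steps decreases $|\E|$, and eventually $\E$ is empty.

Let $\Sigma^+=\{S\mid i+1\in S\Rightarrow i\in S\}$, $\Sigma^-=s\Sigma^+$, and $\Sigma^0=\Sigma^+\cap\Sigma^-$. Let $N=\{u\in U\mid u_{i,i+1}=0\}$ and $u_z=e_{i,i+1}(z)$. Then $U\Sigma$ is the union of $N\Sigma^+$ and the complexes $u_zN\Sigma^-$ for $z\in\ZZ$, and any two of these meet in $N\Sigma^0$.

Put $\I=\N\cup\E$. By Lemma~\ref{cone} we may first retract $U\I$ onto $U(\N\cup(\E\cap\Sigma^-))$. The same lemma gives a retraction $r$ of $N\I$ onto $N(\N\cup(\E\cap\Sigma^+))$. Let $g_z$ be the matrix $\left(\begin{smallmatrix}z+1&z\\1&1\end{smallmatrix}\right)$ in positions $i,i+1$. It normalizes $N$, and
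$$g_z\ZZ^S=u_z\ZZ^S\quad(S\in\Sigma^-),\qquad g_z\ZZ^S=u_{z+1}\ZZ^{sS}\quad(S\in\Sigma^+).$$
Apply $g_zrg_z^{-1}$ to the part of our complex in $u_zN\Sigma^-$, and apply the identity to the part in $N\Sigma^+$. These maps fix all points of $N\Sigma^0$ and $U\N$ in their domains, so they glue. The types in the image lie in $\N$ or in $s(\I\cap\Sigma^+)$. Since $\lambda(sS)\leq\lambda(S)$ on $\Sigma^+$, they lie in $\N\cup\E'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{hemi}]
First, suppose $|Q|=n$. After renumbering, $U_Q=U$. Shell $\Sigma$ in order of distance from the standard chamber. The faces which first appear with a chamber have the same $U$-stabilizer as that chamber, so the shelling lifts and $U\Sigma$ is $(n-3)$-acyclic. This settles $\lambda=0$, where $\I=\Sigma$. With Lemma~\ref{retract} it settles $\lambda\neq0$, $\I=\N$.

For other $\I$, induct on $n$ and then on $|\I|$. Call two sets in $\hat\I-\N$ equivalent if they differ only at indices where $\lambda_i=0$. As $\lambda\neq0$, no class contains both $\emptyset$ and $[n]$. Hence some $S\in\I-\N$ is maximal or minimal in its class, and then $\I-\{S\}$ is admissible. The link of a vertex of type $S$ is the join of two complexes of the kind under discussion, for $\lambda|_S$ and $\lambda|_{[n]-S}$. It is therefore $(n-4)$-acyclic, and adding these vertices preserves $(n-3)$-acyclicity.

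Next, let $\Sigma_Q\subseteq\Sigma$ consist of the unions of blocks of $Q$. We show by downward induction on $m=|Q|$ that $Y^0=U_Q(\I\cap\Sigma_Q)$ is $(m-3)$-acyclic. Split one block as $B'\sqcup B''$. This gives a refinement $Q^+$ with $B'$ first and a refinement $Q^-$ with $B''$ first. Let
$$Y^+=U_Q\{S\in\I\cap\Sigma_{Q^+}\mid B''\subseteq S\Rightarrow B'\subseteq S\},$$
and define $Y^-$ by exchanging $B'$ and $B''$. We have $U_{Q^+}=U_Q\rtimes A$ with $A=\mathrm{Hom}(\ZZ^{B''},\ZZ^{B'})$. The $(m-2)$-acyclic complex $U_{Q^+}(\I\cap\Sigma_{Q^+})$ is the union of $Y^+$ and the translates $aY^-$, any two of which meet in $Y^0$. So for $k\leq m-2$ there is an isomorphism of $\ZZ U_Q$-modules
$$H_k(Y^+,Y^0)\oplus\bigoplus_{a\in A}H_k(aY^-,Y^0)\cong\tilde H_{k-1}(Y^0).$$
The group ring of a finitely generated nilpotent group is Noetherian, so the right side is a Noetherian module. Since $A$ is infinite, $H_k(Y^-,Y^0)=0$. The same argument for $Q^-$ gives $H_k(Y^+,Y^0)=0$. Thus $\tilde H_{k-1}(Y^0)=0$.

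Finally, a chain $\eta$ in $\Sigma$ cuts the blocks of $Q$ into a refinement $Q(\eta)$. Filter the augmented chain complex of $U_Q\I$ by $|Q(\eta)|$. The quotients are sums of complexes $C^{Q'}$, where $C^{Q'}$ is spanned by the translates of the chains with $Q(\eta)=Q'$. We claim that $H_k(C^{Q'})=0$ for $k\leq m-3$, which will finish the proof.

Induct on $|Q'|$. Filter the complex $U_{Q'}(\I\cap\Sigma_{Q'})$, now known to be $(m-3)$-acyclic, by $|Q(\eta)|$ in the same way. Sort its simplices by the flags which they induce on the successive quotients of the flag of $Q$. This writes each filtration quotient as a direct sum of translates of complexes $C^{Q''}$. The top quotient has $C^{Q'}$ as a summand, and the lower ones involve only $|Q''|<|Q'|$. The claim follows from the long exact sequence.
\end{proof}

\section{Construction of a $\Gamma$-complex with stable homology}

For a finite set $N$, the \emph{Volodin space} $V_N$ is the simplicial complex with vertex set $\mathbf{SL}_N(R)$ whose simplices are the finite subsets of cosets $gT^\prec$. Here $\prec$ is any total order on $N$, and $T^\prec$ is the group of matrices over $R$ which are upper unitriangular for $\prec$. Write $V_n=V_{[n]}$. For Volodin spaces, $C_*$ denotes ordered chains, so $C_*(V_n)$ is free over $\ZZ\Gamma$. The goal of this section is:

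\begin{proposition}\label{stable}
For $q\leq n-3$, the abelian group $H_q(V_n)$ is finitely generated. Both $\Gamma$ and the substitution $t\mapsto0$ act on it as the identity.
\end{proposition}

We follow the method of van der Kallen \cite{vdK80} and Suslin \cite{Su82}. The extra degree comes from imposing congruences and applying Vaserstein's theorem in rank two, an idea used for number rings by Church-Farb-Putman \cite{CFP}.

\subsection{Good ideals of $\ZZ[t]$}

A nonzero element of $R$ is \emph{good} if each of its prime factors is nonconstant and has leading coefficient other than $\pm1$. An ideal is \emph{good} if it contains a good element. In particular, $R$ is a good ideal.

\begin{lemma}\label{lift}
If $I$ is good and $m\geq2$, every surjection $R^m\to R/I$ lifts to a surjection $R^m\to R$.
\end{lemma}

\begin{proof}
It is enough to show that elementary matrices act transitively on unimodular rows of length $m$ over $A=R/I$. For $m\geq3$ this is Bass's stable range theorem, as $\dim A\leq1$.

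For $m=2$ we use the following theorem \cite{Va,Li,BMS}. Let $\mathcal O$ be a ring of $S$-integers in a number field, where $S$ contains a finite place, and let $\mathfrak c$ be a nonzero ideal. Then every matrix in $\mathbf{SL_2}(\mathcal O)$ congruent to $1$ modulo $\mathfrak c^2$ is a product of elements of $e_{12}(\mathfrak c)$ and $e_{21}(\mathfrak c)$.

We may assume that $A$ is reduced. Its quotients by minimal primes are finite fields and rings $\ZZ[\theta]$ with $\theta$ algebraic but not integral. So its normalization $\tilde A$ is a product of finite fields and rings $\mathcal O$ as above. Choose an ideal $\mathfrak c$ of finite index in $\tilde A$ which lies in $A$ and is zero in the finite factors. Since $A/\mathfrak c^2$ is finite, elementary operations make a given row congruent to $(1,0)$ modulo $\mathfrak c^2$. It is then the first row of a matrix in $\mathbf{SL_2}(A)$ congruent to $1$ modulo $\mathfrak c^2$. Apply the theorem in each factor of $\tilde A$.
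\end{proof}

\begin{lemma}\label{generic}
Let $I$ be good and $\ell:R^m\to R$ surjective, with $m\geq2$. Given finitely many unimodular vectors $w$ with $\ell(w)\in I$, there is a surjection $\ell'\equiv\ell\pmod I$ for which every $\ell'(w)$ is good.
\end{lemma}

\begin{proof}
Take $\ell$ to be the last coordinate and write $w=(w',w_m)$. The greatest common divisor $f$ of $I$ is good, and $J=f^{-1}I$ lies in no principal prime ideal. We will take $\ell'(w)=w_m+f\xi\cdot w'$ with $\xi\in J^{\oplus(m-1)}$. Vectors with $w'=0$ have $w_m=\pm1$ and can be ignored.

By B.~H.~Neumann's lemma, a group is not covered by finitely many cosets of subgroups of infinite index. So we can choose $\xi_1\in J^{\oplus(m-1)}$ with all $c_w=\xi_1\cdot w'$ nonzero. We can then choose $\xi_0\in J^{\oplus(m-1)}$ so that no prime factor $\pi$ of $tc_w$ divides $a_w=w_m/f+\xi_0\cdot w'$. Indeed, if $\pi$ divides $w'$ the condition is automatic. Otherwise it excludes at most one coset of a subgroup of infinite index, because $R/\pi$ is an infinite domain.

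Fix $N>\deg a_w$ for all $w$, and let $\xi=\xi_0+pt^N\xi_1$ for a large prime number $p$. Then $\ell'(w)=fb_w$, where $b_w=a_w+pt^Nc_w$ has content $1$. The complex roots of $b_w$ stay bounded as $p\to\infty$, so only finitely many monic integer polynomials ever divide $b_w$. Each nonconstant one does so for at most one $p$, as $a_w$ and $t^Nc_w$ are coprime. Hence $b_w$ is good for large $p$.
\end{proof}

\subsection{Complexes of frames}

Let $C$ be a finite set of \emph{colors} and $P$ a finitely generated free $R$-module. A simplex of $F(C,P)$ is a set of pairs $(i,w_i)\in C\times P$ with distinct colors such that the family $(w_i)$ is part of a basis. Fix $c\in C$ and a surjection $\ell:P\to R$. For an ideal $I$, let $F(C,P;\ell,I)$ be the full subcomplex on the vertices $(i,w)$ with $\ell(w)\equiv\delta_{ic}\pmod I$. Thus $F(C,P;\ell,R)=F(C,P)$.

Say that a complex has property $(W_d)$ if it is $d$-connected and the link of each simplex with $s$ vertices is $(d-s)$-connected. A \emph{complete join} over a complex is obtained by replacing each vertex with a nonempty set, and each simplex with the join of the corresponding sets. We use two standard facts.
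\begin{itemize}
\item Property $(W_d)$ passes to complete joins \cite[Proposition 3.5]{HW}.
\item Let $Y\subseteq Z$ be a full subcomplex. If $Lk(\sigma)\cap Y$ is $(d-s)$-connected for each simplex $\sigma$ with $s$ vertices, none in $Y$, then $(Z,Y)$ is $d$-connected \cite[\S2.1]{HV}.
\end{itemize}

\begin{lemma}\label{frames}
If $I$ is good, $\operatorname{rank}P\geq d+3$, and $|C|\geq d+2$, then $Z=F(C,P;\ell,I)$ has property $(W_d)$.
\end{lemma}

\begin{proof}
The case $d=-1$ is clear, and we induct on $d$. Let $\sigma$ be a simplex with $s\leq d+1$ vertices. Let $C'$ be the set of unused colors and $P'$ the quotient of $P$ by the vectors of $\sigma$, so $\operatorname{rank}P'\geq2$. If $\sigma$ uses $c$, its link is a complete join over $F(C',P')$. Otherwise $\ell$ induces a surjection $P'\to R/I$, which has a surjective lift $\ell'$ by Lemma~\ref{lift}, and the link is a complete join over $F(C',P';\ell',I)$. In both cases the link is $(d-s)$-connected.

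Consider a sphere of dimension at most $d$ in $Z$. Links of vertices of color $c$ are $(d-1)$-connected, so we can move the sphere into a finite subcomplex $K$ which avoids that color. By Lemma~\ref{generic} we can change $\ell$, without changing $Z$, so that $\ell(w)$ is good for each vertex $(i,w)$ of $K$.

Let $Y=F(C,P;\ell,0)$. Let $\sigma$ be a simplex of $Z$ spanned by $s\leq d+1$ vertices of $K-Y$. The values of $\ell$ on its vectors generate a good ideal $I'$. By Lemma~\ref{lift} again, $Lk(\sigma)\cap Y$ is a complete join over some $F(C',P';\ell',I')$, so it is $(d-s)$-connected. Hence the sphere can be moved into $Y$. But $Y$ is the join of the nonempty set $\ell^{-1}(1)$ with the $(d-1)$-connected complex $F(C-\{c\},\ker\ell)$, so $Y$ is $d$-connected.
\end{proof}

\subsection{Stability}

\begin{lemma}\label{homotopy}
Let $a\neq j$ in $[n]$, and let $\iota:V_{[n]-j}\to V_n$ be the inclusion.
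\begin{enumerate}
\item For each $g\in\Gamma$, the maps $\iota$ and $g\iota$ are homotopic.
\item Let $\iota':V_{[n]-j}\to V_{[n]-a}\subseteq V_n$ rename the index $a$ as $j$. There is a chain homotopy $h_j$ with $\partial h_j+h_j\partial=\iota-\iota'$ which vanishes on $C_*(V_{[n]-j-a})$ and takes $C_*(V_N)$ into $C_*(V_{N\cup j})$ whenever $a\in N\subseteq[n]-j$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $u$ is $e_{ij}(b)$ or $e_{ji}(b)$, then $\iota$ and $u\iota$ are contiguous: place $j$ last or first in the order. The elements $g$ with $g\iota\simeq\iota$ form a subgroup, and these matrices generate $\Gamma$. This proves part 1.

Let $u_1=u_3=e_{ja}(1)$, $u_2=e_{aj}(-1)$, and $s=u_1u_2u_3$, so that $\iota'(x)=sxs^{-1}$. Let $\phi_0,\dots,\phi_6$ send $x$ to
$$x,\quad u_1x,\quad u_1u_2x,\quad sx,\quad \iota'(x)u_1u_2,\quad \iota'(x)u_1,\quad \iota'(x).$$
Consecutive maps are contiguous. For the first three steps this was just shown. For the last three, place $a$ immediately before or after $j$ in the order.

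Let $p(\phi,\psi)$ be the prism operator with $\partial p+p\partial=\phi-\psi$, and put
$$h_j=\sum_{k=0}^2\big(p(\phi_k,\phi_{k+1})-p(\phi_{6-k},\phi_{5-k})\big).$$
On $V_{[n]-j-a}$ we have $\phi_k=\phi_{6-k}$, so the sum vanishes there. The last assertion holds because each $u_k$ involves only $a$ and $j$.
\end{proof}

\begin{lemma}\label{stability}
If $n\geq q+3$, then $H_q(V_n,V_{n-1})=0$.
\end{lemma}

\begin{proof}
Induct on $q$. Elementary matrices generate $\Gamma$, so $V_n$ is connected and we may assume $q\geq1$.

By Lemma~\ref{frames}, $F=F([n],R^n)$ is $(n-3)$-connected. For a simplex $f=\{(i,w_i)\}_{i\in K}$ of $F$, let $V_f\subseteq V_n$ be the full subcomplex on the matrices with $ge_i=w_i$ for all $i\in K$. If $|K|<n$, we can translate so that $w_i=e_i$. Deleting the rows and columns in $K$ then retracts $V_f$ onto $V_{[n]-K}$. This retraction is contiguous to the identity, as one sees by placing $K$ first in the order.

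The matrices in any simplex of $V_n$ have at least one column in common, and their common columns form a simplex of $F$. Hence the subcomplex $\bigoplus_f[f]\otimes C_*(V_f)$ of $C_*(F)\otimes C_*(V_n)$ projects quasi-isomorphically to $C_*(V_n)$. It follows that the quotient
$$Z=\bigoplus_f[f]\otimes C_*(V_n,V_f)$$
has $H_q(Z)=0$. Consider its spectral sequence, with $E^1_{p,k}=\bigoplus_{\dim f=p}H_k(V_n,V_f)$.

First, we show that each class in $E^1_{p,k}$ with $p\geq2$ and $p+k=q+1$ extends to a cycle of $Z$. We may work at a single $f=\{(i,e_i)\}_{i\in K}$, where $K=\{a\}\sqcup J$. By induction $H_k(V_n,V_{[n]-J})=0$, so the class is represented by a relative cycle $z$ of $(V_{[n]-J},V_{[n]-K})$. For $L=\{j_1<\dots<j_r\}\subseteq J$, put
$$z_L=h_{j_r}\cdots h_{j_1}z\in C_*(V_{([n]-J)\cup L}).$$
By Lemma~\ref{homotopy},
$$\partial z_L\equiv\sum_l(-1)^{r-l}z_{L-j_l}\pmod{C_*(V_{([n]-K)\cup L})}.$$
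With suitable signs, $\sum_L\pm[f|_{K-L}]\otimes z_L$ is therefore a cycle. The faces which omit a color of $J$ cancel against the terms above. The faces which omit $a$ give zero, since $z_L$ lies in $V_{f|_{J-L}}$.

Consequently no higher differential reaches position $(0,q)$, and $d^1:E^1_{1,q}\to E^1_{0,q}$ is onto.

Next, for each vertex $v$ of $F$, translating, retracting and renumbering gives an isomorphism $\theta_v:H_{q-1}(V_v)\to H_{q-1}(V_{n-1})$. By induction, $H_{q-1}(V_N)$ surjects onto $H_{q-1}(V_{n-1})$ for each $N\subset[n-1]$ of size $n-2$. By Lemma~\ref{homotopy}, translations and renumberings act trivially on the latter group. Hence $\theta_v$ is independent of choices, and for an edge $f=\{v,v'\}$ the maps $\theta_v$ and $\theta_{v'}$ agree on $H_{q-1}(V_f)$. Thus $\sum_v\theta_v\partial$ vanishes on the image of $d^1$, which is all of $E^1_{0,q}$. So each boundary map $H_q(V_n,V_v)\to H_{q-1}(V_v)$ is zero.

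Finally, Lemma~\ref{homotopy} shows that the image $B$ of $H_q(V_v)$ in $H_q(V_n)$ does not depend on $v$. We now have $H_q(V_n,V_v)=H_q(V_n)/B$ for all $v$. For an edge $f=\{v,v'\}$, the two maps $H_q(V_n,V_f)\to H_q(V_n)/B$ have as kernels the images of $H_q(V_v,V_f)$ and $H_q(V_{v'},V_f)$. These coincide by part 2 of Lemma~\ref{homotopy}. The two maps also agree on the image of $H_q(V_n)$, which surjects onto their target, so they are equal. The sum map $E^1_{0,q}\to H_q(V_n)/B$ is thus onto and kills the image of $d^1$. Hence $H_q(V_n)/B=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{stable}]
Lemmas~\ref{homotopy} and~\ref{stability} show that $\Gamma$ acts trivially and that $H_q(V_n)=H_q(V_\infty)$, where $V_\infty=\bigcup_mV_m$. By \cite{Su82}, $V_\infty$ is naturally equivalent to the identity component of $\Omega BGL(R)^+$. Its homotopy groups are $K_{i+1}(R)$ for $i\geq1$. Quillen proved that $K_*(\ZZ)\to K_*(R)$ is an isomorphism and that these groups are finitely generated \cite{Qu}. So $t\mapsto0$ induces an idempotent automorphism of $H_q(V_\infty)$, which must be the identity. Also, a connected loop space with finitely generated homotopy groups has finitely generated homology groups.
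\end{proof}

\section{Chains of bounded height}

For a simplex $\tau$ of $\A$, let $V_\tau\subseteq V_n$ consist of the simplices which lie in a left coset of $\Gamma_\tau$. Put
$$D=\bigoplus_\tau[\tau]\otimes C_*(V_\tau)\subseteq C_*(\A)\otimes C_*(V_n).$$
For a given simplex of $V_n$, the $\tau$ with that simplex in $V_\tau$ form a nonempty convex subcomplex of $\A$. Hence $D\to C_*(V_n)$ is a homotopy equivalence of free $\ZZ\Gamma$-complexes.

For a set $A$ of vertices of $\A$, let $D_A$ be the sum of the terms with $\tau\subseteq A$. Its elements are the chains \emph{supported in} $A$. Let $|x|$ be the Euclidean norm on $\A$, which we identify with the space of weights. Let $D^s$ consist of the chains supported in $\{|x|\leq s\}$. This section establishes:

\begin{proposition}\label{push}
Each $D^s$ is homotopy equivalent to a complex of finitely generated projective $\ZZ\Gamma$-modules. There are constants $\rho$ and $r$ such that:
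\begin{enumerate}
\item $H_k(\QQ\otimes_\Gamma D^\rho)\to H_k(\QQ\otimes_\Gamma D)$ is onto for $k\leq n-2$.
\item If $s\geq\rho$, a cycle in $D^s$ of degree at most $n-3$ which bounds in $D$ also bounds in $D^{s+r}$.
\end{enumerate}
\end{proposition}

Say that a vertex $x$ \emph{follows} a weight $\lambda$ if $\lambda_i>\lambda_j$ implies $x_i>x_j$.

\begin{lemma}\label{local}
Each $C_*(V_\tau)$ is quasi-isomorphic to a finite complex of modules of type $FP_\infty$. If $x\notin A$ follows $\lambda$ and $\I=\{S\in\Sigma\mid x+1_S\in A\}$ is $\lambda$-admissible, then $H_k(D_{A\cup x}/D_A)=0$ for $k\leq n-2$.
\end{lemma}

\begin{proof}
Fix a vertex $x$. The ordered partitions $Q$ adapted to $x$ index the faces $[Q]$ of a product of permutohedra, with $\dim[Q]=n-|Q|$. For $\tau\ni x$, each simplex of $V_\tau$ lies in a coset of $U_Q(R)\cap\Gamma_\tau$ for some such $Q$. The set of these $Q$ is given by conditions of the form ``$i$ precedes $j$''. The corresponding faces are dual to the cones of a Coxeter fan lying in an open convex cone, so their union is contractible. Thus $C_*(V_\tau)$ is quasi-isomorphic, naturally in $\tau\ni x$, to
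$$\bigoplus_Q[Q]\otimes\ZZ[\Gamma/(U_Q(R)\cap\Gamma_\tau)].$$
The groups $U_Q(R)\cap\Gamma_\tau$ are finitely generated and nilpotent, which gives the first claim.

The quotient $D_{A\cup x}/D_A$ is the sum of the terms $\tau=x*\eta$ with $\eta\subseteq\I$. Substitute the complex above and filter by $\dim[Q]$. By Section~\ref{stab}, the piece belonging to $Q$ is induced from the augmented chain complex of $U_Q\I$, shifted up by $1+n-|Q|$. Since $x$ follows $\lambda$, each $Q$ is adapted to $\lambda$. By Proposition~\ref{hemi}, this piece has no homology in degrees at most $n-2$.
\end{proof}

\begin{lemma}\label{descend}
Given $r,a>0$, there is $r'$ such that the following holds for all vertices $x$ with $|x|$ large enough. Let $c$ be a chain of degree at most $n-2$ supported within distance $r$ of $x$, with $\partial c\in D^{|x|-a}$. Then there is a chain $b$ supported within distance $r'$ of $x$ with $c-\partial b\in D^{|x|-a+2}$.
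\end{lemma}

\begin{proof}
Fix a unit weight $\lambda$ and an index $i_0$ with $\lambda_{i_0}\neq0$. Represent vertices by integer vectors $y$ with $y_{i_0}=0$. Let $\epsilon$ be the least nonzero value of $|\lambda(S)|$. For a large number $\beta$, consider the finite sets
$$A=\{y\mid\lambda(y)\geq-\beta,\ \epsilon\|y\|_\infty+\lambda(y)\leq\beta\},\qquad A^-=\{y\in A\mid\lambda(y)<1-a\}.$$
Then $A$ contains all vertices with $|y|\leq r$. Also, $y+1_S\in A$ whenever $y\in A-A^-$ and $\lambda(S)<0$.

Add the vertices of $A-A^-$ to $A^-$ in increasing order of $\lambda$, breaking ties by increasing coordinate sum and then arbitrarily. When $y$ is added, the family of $S$ with $y+1_S$ already present is $\lambda$-admissible. The first condition is clear. For the second, suppose $S'\subsetneq S\subsetneq S''$, where $y+1_{S'}$ and $y+1_{S''}$ are present or equal to $y$, and $\lambda_i=0$ on $S''-S'$. Then $i_0\notin S''-S'$, so the representative of $y+1_S$ lies coordinatewise between the other two and has the same value of $\lambda$. Hence it lies in $A$, and it is either in $A^-$ or added before $y+1_{S''}$.

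If $|x|$ is large and $x/|x|$ is close to $\lambda$, then for all $y\in A$ the vertex $x+y$ follows $\lambda$ and
$$\big||x+y|-|x|-\lambda(y)\big|<1.$$
By Lemma~\ref{local}, $H_k(D_{x+A}/D_{x+A^-})=0$ for $k\leq n-2$. The inequality shows that $c$ is a cycle of this quotient and that $D_{x+A^-}\subseteq D^{|x|-a+2}$. This proves the lemma for directions near $\lambda$. The sphere of unit weights is compact, so finitely many $\lambda$ suffice.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{push}]
The first statement follows from Lemma~\ref{local}, as $D^s$ involves only finitely many $\tau$.

The elements $e=[\tau]\otimes(1,g_1,\dots,g_j)$ form a $\ZZ\Gamma$-basis of $D$. Choose a vertex $x_e\in\tau$ for each, and put $a_k=(n+2)(n-1-k)$. We construct an equivariant homotopy $h$ in degrees $k\leq n-2$, and constants $r_k,\rho_k$, so that $\Psi=1-\partial h-h\partial$ satisfies the following for each $e$ of degree $k$:
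\begin{itemize}
\item $he$ and $\Psi e$ are supported within distance $r_k$ of $x_e$;
\item if $|x_e|\geq\rho_k$, then $\Psi e\in D^{|x_e|-a_k}$.
\end{itemize}
Suppose this is done below degree $k$, and let $c=e-h\partial e$. Edges of $\A$ have length less than $n$. So $c$ is supported a bounded distance from $x_e$, and if $|x_e|$ is large then $\partial c=\Psi\partial e$ lies in $D^{|x_e|-a_k-2}$. For such $e$, let $he$ be the chain $b$ of Lemma~\ref{descend}. For the remaining $e$, let $he=0$.

Put $r=\max r_k$ and $\rho=r+1+\max\rho_k$. In degrees at most $n-2$, we have $\Psi(D^s)\subseteq D^{s-1}$ for $s\geq\rho$. So each chain is moved into $D^\rho$ by some power of $\Psi$, which gives part 1. If $z\in D^s$ and $z=\partial c$, then
$$z=\partial\Big(\Psi^Nc+\sum_{l<N}h\Psi^lz\Big).$$
Taking $N$ large gives part 2.
\end{proof}

\section{Cocycles and Cycles in degrees at least $n-1$}

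This section is independent of the previous two. Its goal is:

\begin{proposition}\label{inf}
For each $r\geq1$ there is a surjection $H_{n-2+r}(\Gamma;\QQ)\to\bigwedge^r_\QQ(t\QQ[t])$.
\end{proposition}

We will first rewrite the homology of $\Gamma$ using lattices. We then define a cocycle along a gallery in $\mathcal S$, and construct cycles which cross that gallery.

\subsection{Congruence lattices}

The group $\Gamma^\QQ$ acts transitively on the lattices $gR^n$ with $g\in\mathbf{GL_n}(\QQ[t])$ and $\det g=12$. The stabilizers are isomorphic to $\Gamma$. If $M$ is the $\QQ$-vector space with these lattices as a basis, then Shapiro's lemma gives $H_*(\Gamma;\QQ)=H_*(\Gamma^\QQ;M)$.

For $c=(c_2,\dots,c_n)\in\{0,1\}^{n-1}$, let
$$\Lambda_c=\Big\{y\in R^n\ \Big|\ \sum_{j=2}^n(1+2c_jt^j)y_j\in4R,\quad\sum_{j=1}^nt^{n-j}y_j\in3R\Big\}.$$
The two conditions express $y_n$ modulo $12$ as a linear function of the other coordinates, so $\Lambda_c$ is one of our lattices. The group $e_{12}(12R)$ fixes every $\Lambda_c$. For distinct $i,j\geq2$, the matrix $e_{ij}(6t^j)$ permutes the $\Lambda_c$ by changing $c_j$. It therefore acts by $-1$ on
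$$m=\sum_c(-1)^{c_2+\dots+c_n}\Lambda_c\in M.$$

Let $B\leq\Gamma^\QQ$ be the group of upper-triangular matrices whose entries outside the first row are constant. For each permutation of $\{2,\dots,n\}$, choose a signed permutation matrix in $\SL(\ZZ)$ which represents it and fixes $e_1$, with $1$ representing the identity. Call this set of matrices $W$. The next lemma prevents cancellation among translates of our cycles.

\begin{lemma}\label{rigid}
If $b\Lambda_0=w\Lambda_c$ with $b\in B$ and $w\in W$, then $c=0$, $w=1$, and the diagonal entries of $b$ are all equal.
\end{lemma}

\begin{proof}
Write $g=w^{-1}b=\left(\begin{smallmatrix}\alpha&u\\0&g'\end{smallmatrix}\right)$, where $\alpha$ and $g'$ are constant. Every $\Lambda_c$ meets $\QQ[t]e_1$ in $3Re_1$, so $\alpha=\pm1$. Let $\Lambda_c'$ be the projection of $\Lambda_c$ to the last $n-1$ coordinates. Then $g'\Lambda_0'=\Lambda_c'$.

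The module $\Lambda'_c[1/3]$ is defined by the congruence modulo $4$ alone. When $c=0$, it contains the coefficient of each power of $t$ in each of its elements. The constant matrix $g'$ preserves this property. If $c_i=1$ and $j\notin\{1,i\}$, then the element $(1+2c_jt^j)e_i-(1+2t^i)e_j$ violates it, since its $t^i$-coefficient is $-2e_j$. Thus $c=0$.

The constant vectors in $\Lambda_0'$ form the group $\{y\in3\ZZ^{n-1}\mid\sum y_j\in4\ZZ\}$. As $g'$ preserves this group, $g'\in\mathbf{GL_{n-1}}(\ZZ[1/2])$ and its rational eigenvalues are $\pm1$.

Now invert $2$. The condition $g(3e_j)\in\Lambda_0[1/2]$ shows that the entries of $u$ lie in $R[1/2]$. Modulo $3$, the matrix $g$ preserves the kernel of the row $(t^{n-1},\dots,t,1)$, so it multiplies that row by a scalar. The first entry shows that the scalar is $\alpha$. Comparing the coefficients of $1,t,\dots,t^{n-2}$ gives $g'\equiv\alpha\pmod3$. Since $b=wg$ is upper-triangular, $w=1$. The diagonal entries of $b$ are then $\pm1$ and congruent modulo $3$, so they are equal.
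\end{proof}

\subsection{A cocycle along a gallery}

Fix a free resolution $P_*$ of $\QQ$ over $\QQ\Gamma^\QQ$. For $H\leq\Gamma^\QQ$, write $C_*(H;M)=(P_*\otimes M)_H$. Since $X$ is contractible, $H_*(\Gamma^\QQ;M)$ is the homology of
$$E=(C_*(X)\otimes P_*\otimes M)_{\Gamma^\QQ}=\bigoplus_{\tau\subset\mathcal S}[\tau]\otimes C_*(\Gamma^\QQ_\tau;M).$$

On the subgroup of $B$ where the diagonal entries are all equal,
$$\psi(b)=(b_{12}-b_{12}(0))/b_{11}$$
is a homomorphism to $t\QQ[t]$. By Lemma~\ref{rigid} it is defined on $B_{\Lambda_0}$. Project $M$ to the span of the orbit $B\Lambda_0$, and apply Shapiro's lemma and $\psi$. This gives
$$H_r(B;M)\to H_r(B_{\Lambda_0};\QQ)\to H_r(t\QQ[t];\QQ)=\textstyle\bigwedge^r(t\QQ[t]).$$
Let $\varphi$ be a cocycle on $C_r(B;M)$ which represents this map.

Let $B_0\leq B$ be the subgroup of constant matrices. If $b_0\in B_0$ fixes $b\Lambda_0$, then the diagonal entries of $b_0$ are equal, and $\psi(b^{-1}b_0b)$ is a multiple of $\psi(b_0)=0$. Decomposing $M$ into $B_0$-orbits, we see that $\varphi$ vanishes on $H_r(B_0;M)$. So its restriction to $C_r(B_0;M)$ is a coboundary $\delta\gamma$.

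The chambers of $\mathcal S$ in the prism $\{x_2-x_n\leq1\}$ form a gallery $\mathcal C_0,\mathcal C_1,\dots$, starting at the standard chamber. Orient them coherently, and orient $\mathcal F_l=\mathcal C_{l-1}\cap\mathcal C_l$ as a face of $\mathcal C_{l-1}$. By Section~\ref{stab}, the stabilizers of all these cells lie in $B$, and the stabilizer of $\mathcal C_0$ is $B_0$.

Define $\Phi$ on $E$ in degree $n-2+r$ to be $\varphi$ on each summand $[\mathcal F_l]$, to be $\pm\gamma$ on the summand $[\mathcal C_0]$, and to be zero elsewhere. Then $\Phi$ is a cocycle. Indeed, for $l\geq1$ the faces $\mathcal F_l$ and $\mathcal F_{l+1}$ of $\mathcal C_l$ cancel. For $l=0$ the face $\mathcal F_1$ cancels against $\delta\gamma$ when the sign is chosen correctly. No other chamber of $\mathcal S$ contains any $\mathcal F_l$.

\subsection{Cycles}

\begin{lemma}\label{cycle}
For any $1\leq k_1<\dots<k_r$, there is a cycle $\zeta\in E$ with $\Phi(\zeta)=\pm12^r\,t^{k_1}\wedge\dots\wedge t^{k_r}$.
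\end{lemma}

\begin{proof}
Let $A\cong\ZZ^r$ be generated by the matrices $e_{12}(12t^{k_l})$. Let $Q$ range over the ordered partitions of $\{2,\dots,n\}$. These index the faces $[Q]$ of an $(n-2)$-dimensional permutohedron, whose top face is the partition $Q_0$ with one block. Let $\Theta_Q$ be generated by $A$ and the $e_{ij}(6t^j)$ for which the block of $i$ precedes the block of $j$. This group is finitely generated and nilpotent, and it grows when $Q$ is refined.

For $Q\neq Q_0$, the group $\Theta_Q$ acts on $\QQ m$ by a character of order two. A finitely generated nilpotent group has the same rational homology as its subgroups of finite index, so $H_*(\Theta_Q;\QQ m)=0$. Therefore the complex
$$\bigoplus_Q[Q]\otimes C_*(\Theta_Q;\QQ m)$$
projects quasi-isomorphically onto its $Q_0$ term. Choose a cycle $\sum_Q[Q]\otimes z_Q$ in which $z_{Q_0}$ represents the fundamental class of $A$ tensored with $m$.

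Let $\A'$ be the apartment with coordinates $x_2,\dots,x_n$. Place a large permutohedron in $\A'$, centered at the origin, so that $[Q]$ lies in the convex subcomplex
$$\{x_i-x_j\geq n\text{ whenever the block of $i$ precedes the block of }j\}.$$
Cellular approximation within these subcomplexes gives a chain map $[Q]\mapsto\pi_Q\in C_*(\A')$. For $Q\neq Q_0$ the subcomplexes miss the interior of the standard chamber of $\A'$. So that chamber has coefficient $\pm1$ in $\pi_{Q_0}$.

Embed $\A'$ simplicially in $\A$ by $x_1=d+\min_{j\geq2}x_j$. Take $d$ so large that $x_1-x_j\geq k_r$ for all $j\geq2$ on the support of every $\pi_Q$. Then $\Theta_Q$ fixes $\pi_Q$, and $\zeta=\sum_Q\pi_Q\otimes z_Q$ is a cycle in $E$.

Only the term $Q_0$ contributes to $\Phi(\zeta)$. Each simplex of $\pi_{Q_0}$ is carried into $\mathcal S$ by some $w\in W$. It lands on one of the $\mathcal F_l$ exactly when it comes from a chamber of $\A'$ at the origin, and there is one such simplex for each $w$. Its contribution is a multiple of $\varphi(wz_{Q_0})$, and the coefficients of $wz_{Q_0}$ are the lattices $w\Lambda_c$. By Lemma~\ref{rigid}, only $w=1$ and $c=0$ survive the projection to $B\Lambda_0$. Hence $\Phi(\zeta)$ is, up to sign, the image under $\psi$ of the fundamental class of $A$.
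\end{proof}

The elements in Lemma~\ref{cycle} span $\bigwedge^r(t\QQ[t])$, so Proposition~\ref{inf} follows.

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
Rational cohomology is dual to rational homology, so part 1 follows from Proposition~\ref{inf}.

For part 2, put $Y(R)=\bigcup_\prec BT^\prec\subseteq B\Gamma$, and define $Y(\ZZ)$ in the same way. The rational chain complex of $Y(R)$ is $\QQ\otimes_\Gamma C_*(V_n)$. By Proposition~\ref{push}, $H_k(Y(R);\QQ)$ is finite dimensional for $k\leq n-2$.

The rational chains of a torsion-free nilpotent group are naturally quasi-isomorphic to the Chevalley-Eilenberg complex of its Malcev Lie algebra \cite[\S5]{SW}. Apply this to the groups $T^\prec$ and their intersections. Then $H_*(Y(R);\QQ)$ is the homology of $\sum_\prec\bigwedge^*_\QQ\mathfrak t^\prec$, where $\mathfrak t^\prec$ is the Lie algebra of strictly $\prec$-triangular matrices over $\QQ[t]$.

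The Lie algebra $\QQ[t]\frac{d}{dt}$ acts on this complex. It is simple and infinite dimensional, so it acts trivially on each finite dimensional homology group. The element $t\frac d{dt}$ acts by total degree in $t$, and the degree zero subcomplex computes $H_*(Y(\ZZ);\QQ)$. Hence $H_k(Y(\ZZ);\QQ)=H_k(Y(R);\QQ)$ for $k\leq n-2$.

Now consider the spectral sequence \cite[VII]{Br}
$$E^2_{p,q}=H_p(\Gamma;H_q(V_n;\QQ))\Rightarrow H_{p+q}(Y(R);\QQ).$$
The substitution $t\mapsto0$ acts on it as an idempotent. The kernel $\bar E$ is a spectral sequence which converges to zero in degrees at most $n-2$. By Proposition~\ref{stable}, $\bar E^2_{p,q}=\bar E^2_{p,0}\otimes H_q(V_n;\QQ)$ for $q\leq n-3$. If $p\leq n-2$ were least with $\bar E^2_{p,0}\neq0$, every differential leaving that term would have zero target, a contradiction. So the split surjection $H_p(\Gamma;\QQ)\to H_p(\SL(\ZZ);\QQ)$ is injective for $p\leq n-2$.
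\end{proof}

\begin{proof}[Proof of Theorem~\ref{fin}]
We use the Bieri-Eckmann criterion \cite[Theorem 1.3]{Bi}. For $k\geq1$, a $\ZZ\Gamma$-module $N$ is of type $FP_k$ if and only if, for every direct product $\Pi=\prod\ZZ\Gamma$, the map $\Pi\otimes_\Gamma N\to\prod N$ is bijective and $\mathrm{Tor}_p(\Pi,N)=0$ for $0<p<k$.

The group $\Gamma$ is of type $FP_1$. Suppose it is of type $FP_k$ with $1\leq k\leq n-3$, and consider
$$E^2_{p,q}=\mathrm{Tor}_p(\Pi,H_q(D))\Rightarrow H_{p+q}(\Pi\otimes_\Gamma D).$$
Let $q\leq k$. By Proposition~\ref{stable}, $H_q(D)$ is of type $FP_k$. So $E^2_{p,q}=0$ for $0<p<k$, and the composite
$$E^2_{0,q}\to H_q(\Pi\otimes_\Gamma D)\to\prod H_q(D)$$
is bijective.

The second map is injective by Proposition~\ref{push}. Indeed, any class comes from some $H_q(\Pi\otimes_\Gamma D^s)=\prod H_q(D^s)$ with $s\geq\rho$. If each of its coordinates bounds in $D$, then the class vanishes in $\prod H_q(D^{s+r})=H_q(\Pi\otimes_\Gamma D^{s+r})$.

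Thus the edge maps $E^2_{0,q}\to H_q(\Pi\otimes_\Gamma D)$ are bijective for $q\leq k$. It follows that no nonzero differential leaves position $(k,0)$, and that $E^\infty_{k,0}=0$. Hence $\mathrm{Tor}_k(\Pi,\ZZ)=0$, and $\Gamma$ is of type $FP_{k+1}$. By induction, $\Gamma$ is of type $FP_{n-2}$.

It remains to show that $\Gamma$ is finitely presented when $n\geq4$. In this range the Steinberg group $St_n(R)$ is finitely presented \cite[Theorem 3]{KM}, and it is a perfect central extension of $\Gamma$ \cite{vdK77}. The kernel is therefore a quotient of $H_2(\Gamma;\ZZ)$, which is finitely generated since $\Gamma$ is of type $FP_2$. So $\Gamma$ is finitely presented, and hence of type $F_{n-2}$.
\end{proof}

\end{document}
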